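\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{cleveref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bq}{\mathbf q}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
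\DeclareMathOperator{\re}{Re}

\title{Minkowski's Conjecture on Products of Linear Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical conjecture attributed to Minkowski asserts that every translate of a unimodular lattice in $\R^n$ contains a point whose coordinates have product at most $2^{-n}$ in absolute value. It has been verified for $n\le 10$. We prove it in every dimension, together with the conjectured description of the extremal examples.

The main step is a sharp covering theorem: if the coordinates of a unimodular lattice are suitably rescaled, keeping its covolume, then the lattice translates of any given convex body of volume $n^n/n!$ cover the space. To choose the scaling we use a topological argument, together with tools with which Alon, Buci\'c and Davies balance the weights in their matrix version of the lonely runner problem.
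\end{abstract}

\section{Introduction}

How small can one make a product of $n$ inhomogeneous linear forms in $n$ integer variables? This is one of the oldest questions in the geometry of numbers. In geometric language, we are given a translate $\bb+\Lambda$ of a lattice $\Lambda\subseteq\R^n$ which is \emph{unimodular}, meaning of covolume one, and we look for a point $\bx$ in it with $|x_1\cdots x_n|$ small. The set $(\frac12+\Z)^n$ shows that one cannot always go below $2^{-n}$. Minkowski's conjecture says that this value can always be reached, and that up to rescaling the coordinates no other example is as bad.

Minkowski \cite{Minkowski} proved this for $n=2$. The cases $n=3,4,5$ were settled by Remak \cite{Remak}, Dyson \cite{Dyson} and Skubenko \cite{Skubenko}, and the case $n=6$ by McMullen \cite{McMullen}. Building on McMullen's work, Hans-Gill, Raka and Sehmi \cite{HRS} dealt with $n=7,8$, and Kathuria and Raka \cite{KR} with $n=9,10$. For general $n$, Chebotarev showed in 1934 that the infimum of the product is at most $2^{-n/2}$, and a number of authors have since gained subexponential factors. We refer the reader to \cite{GL} for this history.

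The usual approach has two steps. One first rescales the coordinates to put the lattice in a good position, and then tries to show that its Euclidean covering radius is at most $\sqrt n/2$. McMullen used a topological argument to carry out the first step, with ``good'' meaning that the shortest vectors span $\R^n$. Unfortunately, Regev, Shapira and Weiss \cite{RSW} showed that the second step is then false for $n\ge30$. Shapira and Weiss \cite{SW} proposed to use stable lattices instead, and Solan \cite{Solan} proved that every lattice can be rescaled to a stable one. This led to much work on covering radii under stability assumptions, see \cite{RS,Magazinov} and the very recent paper of Letwin, Reis and Rothvoss \cite{LRR}. A bound of $c\sqrt n$ for stable lattices gives $c^n$ in Minkowski's problem, but to the best of our knowledge the value $c=1/2$ has not been reached.

We prove the conjecture in full. To state it, let $H=\{\bt\in\R^n:\sum_i t_i=0\}$, and for $\bt\in H$ write $e^{\bt}$ for the diagonal matrix with entries $e^{t_1},\ldots,e^{t_n}$. These matrices preserve both volume and the product of the coordinates.

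\begin{thm}\label{thm:main}
Let $\Lambda\subseteq\R^n$ be a unimodular lattice and let $\bb\in\R^n$. Then there is $\bx\in\bb+\Lambda$ with
\[
 |x_1\cdots x_n|\le 2^{-n}.
\]
The inequality can be made strict unless $e^{\bt}(\bb+\Lambda)=(\frac12+\Z)^n$ for some $\bt\in H$.
\end{thm}

Our proof does not go through Euclidean balls. By the AM--GM inequality, it is enough to cover space by translates of the cross-polytope $\sum_i|x_i|\le n/2$, which has volume $n^n/n!$. It turns out that nothing about this body matters except its volume.

\begin{thm}\label{thm:cover}
Let $\Lambda\subseteq\R^n$ be a unimodular lattice and let $K\subseteq\R^n$ be a convex body with $\vol(K)\ge n^n/n!$. Then there is $\bt\in H$ for which
\[
 K+e^{\bt}\Lambda=\R^n.
\]
\end{thm}

The constant is best possible. Indeed, the simplex $\{\bx\ge\zero:\sum_i x_i\le s\}$ has volume $s^n/n!$, and its translates by $e^{\bt}\Z^n$ cover $\R^n$ only if $s\ge\sum_i e^{t_i}\ge n$.

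\subsection{Prescribed signs and Euclidean minima}

Other choices of $K$ allow us to prescribe the signs of some of the coordinates.

\begin{cor}\label{cor:signs}
Let $0\le k\le n$. Every translate of a unimodular lattice in $\R^n$ contains a point $\bx$ with $x_1,\ldots,x_k\ge0$ and $|x_1\cdots x_n|\le 2^{k-n}$.
\end{cor}

This is sharp for every $k$, as shown by translates of $\Z^n$. The cases $k=n$ and $k=n-1$ are theorems of Chalk \cite{Chalk} and Cole \cite{Cole}.

Much of the interest in Minkowski's conjecture comes from the Euclidean algorithm in number fields, where it has the following consequence.

\begin{cor}\label{cor:fields}
Let $L$ be a totally real number field of degree $n$ and discriminant $D_L$. For every $\xi\in L$ there is an algebraic integer $\eta\in L$ with $|N_{L/\mathbb Q}(\xi-\eta)|\le 2^{-n}\sqrt{D_L}$.
\end{cor}

For comparison, Bayer-Fluckiger \cite{Bayer} proved the bound $2^{-n}|D_L|$ for all number fields.

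\subsection{Balancing the weights}

Our proof shares some features with a recent argument of Alon, Buci\'c and Davies \cite{ABD}, who also look for a point of a shifted periodic set by putting weights $e^{t_i}$ on the coordinates. In their argument either some proper subspace is \emph{tight}, or the weights can be chosen so that all coordinates have the same leverage. The weights come from a log-determinant function, which goes back to Barthe \cite{Barthe} and which they control using the Cauchy--Binet formula and a greedy basis.

We also associate a tight subspace with our problem, but now it depends on the weights. Using the same function, leverages and greedy bases, we show that for some choice of weights it has to be the whole space. This is \Cref{lem:balance} below. It belongs to the family of topological results of McMullen \cite{McMullen}, Levin, Shapira and Weiss \cite{LSW}, and Solan \cite{Solan}, but the tools from \cite{ABD} give it a short direct proof.

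In \cite{ABD} the point is then found by a local modification of a least squares solution. We have no such modification available, and use complex geometry in its place. Here too we borrow several ideas. Averaging the orders of vanishing over a basis is due to Fujita and Odaka \cite{FO}, see also \cite{BJ}, and our count at a smooth point is that of Fujita \cite{Fujita}. Bases adapted to two filtrations were used by Abban and Zhuang \cite{AZ}, and by Zhuang \cite{Zhuang} to obtain a unique minimal destabilizing center. Producing sections from an isolated singularity is the standard approach to Fujita's freeness conjecture \cite{AS,Kawamata}, and Nazarov \cite{Nazarov} applied H\"ormander's estimate to convex bodies. We understand that arguments of a similar kind appear in recent work on Fujita's freeness conjecture and on Ehrhart's volume conjecture, although we use no results from that work.

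\section{Covering by a rescaled lattice}

\subsection{Preliminaries}

From now on we fix a unimodular lattice $\Lambda\subseteq\R^n$. All our results are immediate for $n=1$, so we assume $n\ge2$. We write $|\cdot|$ for the Euclidean norm and $H_R$ for the set of $\bt\in H$ with $|\bt|\le R$. A subspace of $\R^n$ is \emph{rational} if it is spanned by vectors of $\Lambda$.

For the equality case of \Cref{thm:main} we need to let the convex body vary with $\bt$. So we will prove the following version of \Cref{thm:cover}.

\begin{thm}\label{thm:family}
Let $r\ge1$ and let $(K_{\bt})_{\bt\in H}$ be a family of convex bodies which is continuous in the Hausdorff metric. Suppose that each $K_{\bt}$ has volume $n^n/n!$, has the origin in its interior, and lies in the ball of radius $r$ about the origin. Then $K_{\bt}+e^{\bt}\Lambda=\R^n$ for some $\bt\in H$.
\end{thm}

Let us call a map $\bt\mapsto W(\bt)$ from $H_R$ to the nonzero subspaces of $\R^n$ a \emph{$C$-selection} if the following hold for every $\bt\in H_R$.
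\begin{enumerate}
\item[(i)] $W(\bt)$ is spanned by vectors $\bx\in\Lambda$ with $|e^{\bt}\bx|\le C$.
\item[(ii)] $W(\bt')\subseteq W(\bt)$ for all $\bt'\in H_R$ sufficiently close to $\bt$.
\end{enumerate}
A good example to keep in mind is the span of those $\bx\in\Lambda\setminus\{\zero\}$ which minimize $|e^{\bt}\bx|$. The proof has two ingredients. The first says that every selection takes the value $\R^n$.

\begin{lem}\label{lem:balance}
For every $C\ge1$ there is $R=R(\Lambda,C)>0$ such that every $C$-selection on $H_R$ has $W(\bt)=\R^n$ for some $\bt\in H_R$.
\end{lem}

The second provides a selection for which this value certifies a covering.

\begin{lem}\label{lem:tight}
Let $(K_{\bt})$ and $r$ be as in \Cref{thm:family}, and let $R>0$ and $0<\eps<1$. There is a $4r$-selection on $H_R$ such that
\[
 W(\bt)=\R^n\implies(1+\eps)K_{\bt}+e^{\bt}\Lambda=\R^n .
\]
\end{lem}

\subsection{Deducing the covering theorems}

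We first show how the two lemmas fit together. \Cref{lem:balance} is proved in the next subsection, and \Cref{lem:tight} in \Cref{sec:tight}.

\begin{proof}[Proof of \Cref{thm:family}]
Let $R=R(\Lambda,4r)$, and note that it does not depend on $\eps$. For every $j\ge2$ the lemmas give $\bt_j\in H_R$ with $(1+1/j)K_{\bt_j}+e^{\bt_j}\Lambda=\R^n$. Passing to a subsequence, we may assume that $\bt_j\to\bt$. Given $\by\in\R^n$, choose $\bx_j\in\Lambda$ with $\by-e^{\bt_j}\bx_j\in(1+1/j)K_{\bt_j}$. The $\bx_j$ are bounded, so some $\bx$ occurs infinitely often among them. In the limit we get $\by-e^{\bt}\bx\in K_{\bt}$.
\end{proof}

\Cref{thm:cover} follows by translating and shrinking $K$, and taking a constant family.

\subsection{The auxiliary balancing lemma}

\begin{proof}[Proof of \Cref{lem:balance}]
Let $W$ be a rational subspace of dimension $k$, where $0<k<n$. Take an $n\times k$ matrix whose columns form a basis of $\Lambda\cap W$. Denote its rows by $\ba_1^{\mathsf T},\ldots,\ba_n^{\mathsf T}$ and its minor with row set $I$ by $p_I$. By the Cauchy--Binet formula, the logarithm of the covolume of $e^{\bt}(\Lambda\cap W)$ is
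\[
 F_W(\bt)=\frac12\log\det\sum_{i=1}^n e^{2t_i}\ba_i\ba_i^{\mathsf T}
 =\frac12\log\sum_{|I|=k}p_I^2\,e^{2\ip{\one_I}{\bt}},
\]
where $\one_I$ is the indicator vector of $I$. This is a convex function of $\bt\in\R^n$. Its gradient $\boldsymbol\lambda_W$ at the origin is the vector of leverages $\ba_i^{\mathsf T}(\sum_j\ba_j\ba_j^{\mathsf T})^{-1}\ba_i\in[0,1]$.

Let $I_W$ be the greedy basis, that is, the set of $i$ for which $\ba_i$ is not in the span of $\ba_1,\ldots,\ba_{i-1}$. Equivalently, $i\in I_W$ if some vector of $W$ has its first nonzero coordinate in position $i$. Hence $W\subseteq W'$ implies $I_W\subseteq I_{W'}$. We have $p_{I_W}\neq0$, and
\[
 F_W(\bt)\ge F_W(\zero)+\ip{\boldsymbol\lambda_W}{\bt},
 \qquad
 F_W(\bt)\ge\log|p_{I_W}|+\ip{\one_{I_W}}{\bt}.
\]
Put $\bv_W=(1-\tau_W)\boldsymbol\lambda_W+\tau_W\one_{I_W}$, and let $\bu_W$ be its orthogonal projection to $H$, so that $|\bu_W|\le\sqrt n$. If $\tau_W>0$ is small enough, then averaging the two inequalities gives
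\begin{equation}\label{eq:support}
 F_W(\bt)\ge g_W+\ip{\bu_W}{\bt}\quad\text{for all }\bt\in H,
 \qquad\text{where }g_W:=F_W(\zero)-1 .
\end{equation}

There are only countably many rational subspaces. So we can also choose the numbers $\tau_W$ to be algebraically independent over the field generated by the coordinates of all the $\boldsymbol\lambda_W$. By a \emph{flag} we mean a chain $W_1\subset\cdots\subset W_{n-1}$ of rational subspaces with $\dim W_k=k$. For any flag, $\det(\bv_{W_1},\ldots,\bv_{W_{n-1}},\one)$ is a polynomial in the $\tau_{W_k}$ over this field. Since the greedy bases are nested, it equals $\pm1$ when all the variables equal $1$. It is therefore nonzero for our choice, and so
\begin{equation}\label{eq:independent}
 \bu_{W_1},\ldots,\bu_{W_{n-1}}\text{ are linearly independent for every flag.}
\end{equation}

The exterior powers of $\Lambda$ are discrete, so only finitely many $W$ have $g_W$ below any given bound. Let $g$ be the least value of $g_W$, and put $C_1=n\log(2C)$.

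\begin{claim*}
There is $\gamma>0$ such that for every flag and every probability vector $(\theta_1,\ldots,\theta_{n-1})$ with $\sum_k\theta_kg_{W_k}\le C_1$, we have $|\sum_k\theta_k\bu_{W_k}|\ge\gamma$.
\end{claim*}

To see this, suppose that $\sum_k\theta_k\bu_{W_k}\to\zero$ along a sequence of such flags and probability vectors. Pass to a subsequence along which each $\theta_k$ converges and, for each $k$, either $W_k$ is constant or $g_{W_k}\to\infty$. In the latter case $\theta_k\to0$, because all the $g_W$ are at least $g$. In the limit, a convex combination of the $\bu_{W_k}$ with $W_k$ constant vanishes. This contradicts \eqref{eq:independent} and proves the claim.

Choose $R>0$ with $\gamma R>C_1-g$, and suppose that some $C$-selection on $H_R$ never takes the value $\R^n$. Our plan is to average the vectors $\bu_W$ into a continuous vector field and to apply Brouwer's theorem.

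By (ii) and the Lebesgue number lemma there is $0<\delta<\log2$ with the following property. For each $\bt\in H_R$, the spaces $W(\bt')$ with $|\bt'-\bt|<\delta$ all lie in a single value of the selection, and hence in a proper subspace. Fix a finite set $\mathcal T\subseteq H_R$ having a point within $\delta/2$ of every point of $H_R$. For $\delta/2<s<\delta$ let
\[
 W(\bt,s)=\sum_{\bt'\in\mathcal T,\ |\bt'-\bt|<s}W(\bt'),
 \qquad\text{and put}\qquad
 Y(\bt)=\frac2\delta\int_{\delta/2}^{\delta}\bu_{W(\bt,s)}\,ds .
\]
Each $W(\bt,s)$ is a nonzero proper rational subspace. Moving $\bt$ by $\eta$ changes $W(\bt,s)$ only for a set of $s$ of measure at most $|\mathcal T|\eta$, so $Y:H_R\to H$ is continuous.

For fixed $\bt$ the spaces $W(\bt,s)$ form a chain, which we may complete to a flag. Thus $Y(\bt)=\sum_k\theta_k\bu_{W_k}$ for some flag and some probability vector. By (i), each $W(\bt,s)$ is spanned by lattice vectors with $|e^{\bt}\bx|\le e^\delta C\le2C$. Hadamard's inequality then gives $F_{W(\bt,s)}(\bt)\le C_1$, and by \eqref{eq:support},
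\begin{equation}\label{eq:inward}
 \ip{Y(\bt)}{\bt}\le C_1-\sum_k\theta_kg_{W_k}\le C_1-g .
\end{equation}

Consider the map sending $\bt$ to the point of $H_R$ nearest to $\bt+Y(\bt)$. By Brouwer's theorem it has a fixed point $\bt$. At this point $Y(\bt)=\kappa\bt$ with $\kappa\ge0$, and $\kappa=0$ unless $|\bt|=R$. In particular, the left-hand side of \eqref{eq:inward} is nonnegative, so the claim applies and gives $|Y(\bt)|\ge\gamma$. Hence $|\bt|=R$ and $\ip{Y(\bt)}{\bt}\ge\gamma R>C_1-g$, contradicting \eqref{eq:inward}.
\end{proof}

\textbf{Remark.} It may help to compare this with \cite{ABD}. There the subspace is fixed, and one looks for weights at which its leverages are all equal, that is, at which their projection to $H$ vanishes. Here the vector $Y(\bt)$ plays the role of this projection. Brouwer's theorem forces it to nearly vanish somewhere, while the greedy bases show that this cannot happen along a chain of proper subspaces.

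\section{Finding the tight subspaces}\label{sec:tight}

In this section we prove \Cref{lem:tight}. We will produce lattice points as frequencies of exponential sums, and there are three steps. First, we attach a subspace to any weighted family of finite subsets of $\Lambda$, by looking at where the exponential sums with these frequencies vanish the most. Next, we state an interpolation lemma which turns singularities into exponential sums. Finally, we apply both to the sets of lattice points in large dilates of our bodies.

\subsection{Divisors over a torus}

Let $\Lambda^*$ be the dual lattice and let $T=\C^n/2\pi i\Lambda^*$. This is an algebraic torus, isomorphic to $(\C^*)^n$, whose group law we write additively. Its regular functions are the finite sums
\[
 f(\bz)=\sum_{\bx\in\Lambda}c_{\bx}e^{\ip{\bx}{\bz}},
\]
where $\ip\cdot\cdot$ is extended bilinearly. The \emph{frequencies} of $f$ are the $\bx$ with $c_{\bx}\ne0$. Every closed irreducible subgroup of $T$ has the form
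\[
 Z_W=\{\bz: e^{\ip{\bx}{\bz}}=1\text{ for all }\bx\in\Lambda\cap W\}
\]
for a unique rational subspace $W$, and this correspondence reverses inclusions.

We recall some standard terminology, see \cite{Kollar}. A \emph{divisor over $T$} is a prime divisor $E$ on a smooth variety with a proper birational morphism to $T$. Its \emph{center} is its image in $T$, which is a proper closed irreducible subvariety. We write $\ord_Ef$ for the order of vanishing along $E$ of the pullback of $f$. The \emph{log discrepancy} $A(E)$ is one plus the order of vanishing of the Jacobian of the morphism along $E$. For example, blowing up the origin gives a divisor $E_0$ with $A(E_0)=n$, and $\ord_{E_0}f$ is the usual order of vanishing of $f$ at the origin.

Let $D=\sum_ic_i\dv f_i$, where the $c_i\ge0$ are real and the $f_i$ are nonzero regular functions, and put $\ord_ED=\sum_ic_i\ord_Ef_i$. We say that $D$ is \emph{log canonical} if $\ord_ED\le A(E)$ for every $E$. In that case, the centers of those $E$ for which equality holds are the \emph{log canonical centers} of $D$. We will use the following theorem, due to Kawamata \cite{Kawamata} for rational coefficients; see \cite[Theorem 9.1]{Fujino} for real ones.

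\begin{prop}\label{prop:centers}
If $D$ is log canonical, then the intersection of any two of its log canonical centers is a union of log canonical centers.
\end{prop}

For a plurisubharmonic function $\varphi$, let $N(\varphi)$ be the closed set of points in no neighborhood of which $e^{-2\varphi}$ is integrable. The next proposition is the usual change of variables on a resolution, see \cite[Section 3]{Kollar}.

\begin{prop}\label{prop:integrable}
Let $D=\sum_ic_i\dv f_i$ be as above and let $\varphi_D=\sum_ic_i\log|f_i|$.
\begin{enumerate}
\item[(a)] If $D$ is log canonical and $0<\theta<1$, then $N(\theta\varphi_D)$ is empty.
\item[(b)] Let $g_1,\ldots,g_k$ be nonzero regular functions and let $\theta,c>0$. If $\theta\ord_ED+c\min_j\ord_Eg_j\ge A(E)$, then $N(\theta\varphi_D+c\log\max_j|g_j|)$ contains the center of $E$.
\end{enumerate}
\end{prop}

\subsection{Tight divisors}

For a finite nonempty set $P\subseteq\Lambda$, let $V_P$ be the space of regular functions with frequencies in $P$. It has dimension $|P|$ and is invariant under translations of $T$. For a divisor $E$ over $T$ put
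\[
 S_P(E)=\sum_{j\ge1}\dim\{f\in V_P:\ord_Ef\ge j\}.
\]
A basis is \emph{adapted} to a chain of subspaces if each member of the chain is spanned by a subset of the basis. We say that a basis of $V_P$ is adapted to $E$ if it is adapted to the chain appearing in this sum. For any basis of $V_P$, the sum of $\ord_Ef$ over its elements is at most $S_P(E)$, with equality if the basis is adapted to $E$. We will twice use the elementary fact that any two chains of subspaces of a finite-dimensional space have a common adapted basis.

Fix a finite family $\Pcal$ of such sets $P$. We call $\nu\in\R_{\ge0}^{\Pcal}$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
 \sum_{P\in\Pcal}\nu(P)S_P(E)\le A(E)
\end{equation}
for every divisor $E$ over $T$. For admissible $\nu$, we say that $E$ is \emph{tight} if equality holds. Any choice of a basis $\mathcal B_P$ of each $V_P$ gives a divisor
\begin{equation}\label{eq:D}
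 D=\sum_{P\in\Pcal}\nu(P)\sum_{f\in\mathcal B_P}\dv f ,
\end{equation}
and $\nu$ is admissible precisely when all these divisors are log canonical. As they form a bounded family, finitely many of the conditions \eqref{eq:admissible} imply the rest. This is a routine application of generic smoothness, and we give the details in the appendix.

\begin{lem}\label{lem:finite}
There are divisors $E_1,\ldots,E_l$ over $T$ such that $\nu\in\R_{\ge0}^{\Pcal}$ is admissible if and only if \eqref{eq:admissible} holds for $E_1,\ldots,E_l$.
\end{lem}

Let us call $\nu$ \emph{critical} if it is admissible and has a tight divisor. We can now define the tight subspace.

\begin{lem}\label{lem:subtorus}
For every critical $\nu$ there is a nonzero rational subspace $W_\nu$ such that $Z_{W_\nu}$ is the center of a tight divisor, and is contained in every center of a tight divisor which passes through the origin. Moreover, $W_{\nu'}\subseteq W_\nu$ for all critical $\nu'$ sufficiently close to $\nu$.
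\end{lem}

\begin{proof}
Call the center of a tight divisor a \emph{tight center}. Since each $V_P$ is translation invariant, every translate of a tight center is a tight center. In particular, there is one through the origin. Let $Z$ be such a center of least dimension.

Let $Z'$ be any tight center through the origin, and let $E,E'$ be tight divisors with centers $Z,Z'$. Choose the bases in \eqref{eq:D} to be adapted to both $E$ and $E'$. Then $D$ is log canonical, and both $Z$ and $Z'$ are log canonical centers of $D$. By \Cref{prop:centers}, there is a divisor $E''$ with $\ord_{E''}D=A(E'')$ whose center passes through the origin and lies in $Z\cap Z'$. The left-hand side of \eqref{eq:admissible} for $E''$ is at least $\ord_{E''}D$, so $E''$ is tight. By minimality its center is $Z$, and hence $Z\subseteq Z'$.

For $\bz\in Z$ we may take $Z'=Z-\bz$. Comparing dimensions gives $Z-\bz=Z$, so $Z$ is a subgroup. It is closed, irreducible and proper, and therefore equals $Z_{W_\nu}$ for a nonzero rational subspace $W_\nu$.

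For the last part, note that the admissible vectors form a polyhedron by \Cref{lem:finite}. If $\nu'$ is close enough to $\nu$, then every face containing $\nu'$ also contains $\nu$. For any divisor $E$, the admissible vectors for which $E$ is tight form a face. So every divisor which is tight for $\nu'$ is tight for $\nu$. This gives $Z_{W_\nu}\subseteq Z_{W_{\nu'}}$, as required.
\end{proof}

\subsection{An interpolation lemma}

For a convex body $Q$, write $h_Q(\by)=\max_{\bx\in Q}\ip{\bx}{\by}$. If $f$ has its frequencies in $Q$, then $\log|f(\bz)|\le h_Q(\re\bz)+O(1)$. The following lemma goes in the opposite direction. It is a standard consequence of H\"ormander's $L^2$ estimate, so its proof is also left to the appendix.

\begin{lem}\label{lem:interpolation}
Let $\Gamma\subseteq\R^n$ be a lattice and let $Q\subseteq\R^n$ be a convex body. Let $\varphi$ be a $2\pi i\Gamma^*$-periodic plurisubharmonic function on $\C^n$ with $\varphi(\bz)\le h_Q(\re\bz)+O(1)$, and let $\bq$ be an isolated point of $N(\varphi)$. Then there is a function
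\[
 F(\bz)=\sum_{\bx\in\Gamma\cap Q}c_{\bx}e^{\ip{\bx}{\bz}}
\]
with $F(\bq)=1$ which vanishes on $N(\varphi)\setminus(\bq+2\pi i\Gamma^*)$. In particular, $\Gamma\cap Q$ is nonempty.
\end{lem}

\subsection{Completing the construction}

\begin{proof}[Proof of \Cref{lem:tight}]
Put $Q_{\bt}=e^{-\bt}K_{\bt}$ and $\|\bx\|_{\bt}=\min\{s\ge0:\bx\in sQ_{\bt}\}$. Let $m$ be a large integer, and let $\Pcal$ be the finite family of sets $\Lambda\cap sQ_{\bt}$ with $\bt\in H_R$ and $m\le s\le m+1$. For $P\in\Pcal$, let $\mu_{\bt}(P)$ be the length of the set of $s\in[m,m+1]$ for which $\Lambda\cap sQ_{\bt}=P$. These numbers sum to one. The set in question is the part of $[m,m+1]$ between $\max_{\bx\in P}\|\bx\|_{\bt}$ and $\min_{\bx\in\Lambda\setminus P}\|\bx\|_{\bt}$, so $\mu_{\bt}$ is continuous in $\bt$.

\medskip\noindent\textbf{Step 1:} defining the selection.

Let $M=(mn)^n/n!$ be the volume of $mQ_{\bt}$. The bodies $Q_{\bt}$ with $\bt\in H_R$ form a compact family. Hence, as $m\to\infty$, uniformly over $\bt\in H_R$ and over $P$ with $\mu_{\bt}(P)>0$,
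\begin{equation}\label{eq:count}
 |P|=(1+o(1))M,\qquad
 \sum_{\bx\in P}\|\bx\|_{\bt}=(1+o(1))\frac{n}{n+1}\,mM .
\end{equation}
Vanishing to order $j$ at the origin imposes at most $\binom{n+j-1}{n}$ linear conditions. So for the same sets $P$,
\begin{equation}\label{eq:jets}
 S_P(E_0)\ge\sum_{j=1}^{mn}\left(|P|-\binom{n+j-1}{n}\right)
 =mn|P|-\binom{n+mn}{n+1}
 =(1+o(1))\frac{n}{n+1}\,mnM .
\end{equation}
In particular, large multiples of $\mu_{\bt}$ are not admissible. Let $\nu_{\bt}=c_{\bt}\mu_{\bt}$ be the largest admissible multiple. By \Cref{lem:finite}, $1/c_{\bt}$ is the maximum over $1\le i\le l$ of $\sum_P\mu_{\bt}(P)S_P(E_i)/A(E_i)$. Thus $\nu_{\bt}$ is critical and depends continuously on $\bt$. We set
\[
 W(\bt)=W_{\nu_{\bt}} .
\]
By \Cref{lem:subtorus}, this is a nonzero rational subspace and (ii) holds.

Applying \eqref{eq:admissible} to $E_0$ and using \eqref{eq:jets} gives $c_{\bt}\cdot\frac n{n+1}mM\le1+o(1)$. Together with \eqref{eq:count}, this allows us to fix $m$ so that
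\begin{equation}\label{eq:budget}
 \sum_{P\in\Pcal}\nu_{\bt}(P)\sum_{\bx\in P}\|\bx\|_{\bt}\le1+\frac\eps4
 \qquad\text{for all }\bt\in H_R .
\end{equation}
This is the only place where the value of the volume is used.

\medskip\noindent\textbf{Step 2:} a function which is singular exactly along the subtorus.

Fix $\bt\in H_R$, and write $W=W(\bt)$, $Q=Q_{\bt}$ and $h(\bz)=h_Q(\re\bz)$. Since the origin is interior to $Q$, the function $h(\bz)$ is at least a positive multiple of $|\re\bz|$. Let $E$ be a tight divisor for $\nu_{\bt}$ with center $Z_W$.

For each $P$, choose a basis of $V_P$ which is adapted both to $E$ and to the chain of subspaces $V_{P\cap sQ}$, $s\ge0$. Let $D$ be the resulting divisor \eqref{eq:D}, with $\nu=\nu_{\bt}$. It is log canonical, and $\ord_ED=A(E)$. Because of the second chain, the basis of $V_P$ can be indexed as $(f_{\bx})_{\bx\in P}$ so that $f_{\bx}$ has its frequencies in $\|\bx\|_{\bt}Q$. It follows from \eqref{eq:budget} that
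\[
 \varphi_D\le\left(1+\frac\eps4\right)h+O(1).
\]

Let $\bu_1,\ldots,\bu_k$ be a basis of $\Lambda\cap W$ and let $g_j(\bz)=e^{\ip{\bu_j}{\bz}}-1$. The common zero set of the $g_j$ is $Z_W$, so $\ord_Eg_j\ge1$ for all $j$. For $0<\eta<1$ put
\[
 \varphi=(1-\eta)\varphi_D+\eta A(E)\log\max_j|g_j| .
\]
By \Cref{prop:integrable}(b), the set $N(\varphi)$ contains $Z_W$. Away from $Z_W$ the second term is locally bounded, so by part (a) it contains nothing else. The second term is also at most $O(\eta)h+O(1)$. Taking $\eta$ small, we obtain
\begin{equation}\label{eq:phi}
 N(\varphi)=Z_W,\qquad \varphi\le\left(1+\frac\eps2\right)h+O(1).
\end{equation}
From now on we regard $\varphi$ as a periodic function on $\C^n$, and $Z_W$ as a subgroup of $\C^n$.

\medskip\noindent\textbf{Step 3:} the covering.

Suppose that $W=\R^n$. Then $Z_W=2\pi i\Lambda^*$, so the origin is an isolated point of $N(\varphi)$. For any $\by\in\R^n$, we may apply \Cref{lem:interpolation} to the function $\varphi(\bz)-\ip{\by}{\re\bz}$, the lattice $\Lambda$ and the body $(1+\eps)Q-\by$. We conclude that this body meets $\Lambda$. Hence $(1+\eps)Q+\Lambda=\R^n$, and multiplying by $e^{\bt}$ gives the desired covering.

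\medskip\noindent\textbf{Step 4:} short vectors span $W$.

It remains to verify (i). Let $W'$ be the span of the vectors $\bx\in\Lambda\cap W$ with $|e^{\bt}\bx|\le4r$, and suppose that $W'\neq W$. Choose $\bq\in\R^n$ which is orthogonal to $W'$ but not to $W$, so that $\bq\notin Z_W$. Let $\bv_1,\ldots,\bv_n$ be a basis of $\Lambda$, let $d$ be a large integer, and put
\[
 \Gamma=\frac1d\Lambda,\qquad
 \widetilde\varphi(\bz)=\varphi(\bz)+n\log\max_j\bigl|e^{\ip{\bv_j}{\bz-\bq}/d}-1\bigr| .
\]
This function is $2\pi i\Gamma^*$-periodic, and for large $d$ it is at most $(1+\eps)h+O(1)$. The added term is locally bounded away from $\bq+2\pi i\Gamma^*$, and equals $n\log|\bz-\bq|+O(1)$ near $\bq$. Therefore $N(\widetilde\varphi)$ is the disjoint union of $Z_W$ and $\bq+2\pi i\Gamma^*$. \Cref{lem:interpolation} now gives a sum $F=\sum_{\bx}c_{\bx}e^{\ip{\bx}{\cdot}}$ with frequencies in $\Gamma\cap(1+\eps)Q$, which vanishes on $Z_W$ and has $F(\bq)=1$.

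The group $Z_W$ contains both $W^\perp$ and $2\pi i\Lambda^*$. So two frequencies give the same character of $Z_W$ precisely when they differ by an element of $\Lambda\cap W$. Distinct characters are linearly independent, and hence the coefficients $c_{\bx}$ sum to zero over each coset of $\Lambda\cap W$. If two frequencies $\bx,\bx'$ lie in the same coset, then $e^{\bt}\bx,e^{\bt}\bx'\in2K_{\bt}$ shows that $\bx-\bx'\in W'$, so $\ip{\bx}{\bq}=\ip{\bx'}{\bq}$. Summing over the cosets, we get $F(\bq)=0$, which is a contradiction.
\end{proof}

\section{Products of linear forms}

We now derive the remaining results from the introduction.

\subsection{Minkowski's conjecture}

\begin{proof}[Proof of \Cref{thm:main}]
Suppose that $|x_1\cdots x_n|\ge2^{-n}$ for every point of $X=\bb+\Lambda$. It is enough to show that $e^{\bt}X=(\frac12+\Z)^n$ for some $\bt\in H$, since then $X$ has a point at which equality holds.

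By the AM--GM inequality, $\|e^{\bt}\bx\|_1\ge n/2$ for all $\bx\in X$ and $\bt\in H$, with equality only if $e^{\bt}\bx\in\{\pm\frac12\}^n$. For $\boldsymbol\sigma\in\{\pm1\}^n$, let $X_{\boldsymbol\sigma}$ be the set of points of $X$ with sign pattern $\boldsymbol\sigma$, and put
\[
 d_{\boldsymbol\sigma}(\bt)=\min\Bigl\{n,\ \min_{\bx\in X_{\boldsymbol\sigma}}\|e^{\bt}\bx\|_1\Bigr\},
 \qquad
 L_{\bt}=\{\by\in\R^n:\ip{\boldsymbol\sigma}{\by}\le d_{\boldsymbol\sigma}(\bt)\text{ for all }\boldsymbol\sigma\}.
\]
Each $d_{\boldsymbol\sigma}$ is continuous, being locally a minimum of finitely many continuous functions, and takes values in $[n/2,n]$. So $(L_{\bt})$ is a continuous family of convex bodies lying between the $\ell_1$-balls of radii $n/2$ and $n$. No point of $X$ has a zero coordinate, so by construction the interior of $L_{\bt}$ is disjoint from $e^{\bt}X$.

\medskip\noindent\textbf{Case 1:} for some $\bt$ we have $d_{\boldsymbol\sigma}(\bt)=n/2$ for all $\boldsymbol\sigma$.

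Then $e^{\bt}X$ contains $\{\pm\frac12\}^n$, and taking differences gives $\Z^n\subseteq e^{\bt}\Lambda$. Both lattices are unimodular, so they are equal and $e^{\bt}X=(\frac12+\Z)^n$.

\medskip\noindent\textbf{Case 2:} for every $\bt$ there is $\boldsymbol\sigma$ with $d_{\boldsymbol\sigma}(\bt)>n/2$.

For such a $\boldsymbol\sigma$, the point $\boldsymbol\sigma/2$ is interior to $L_{\bt}$. So $L_{\bt}$ strictly contains the $\ell_1$-ball of radius $n/2$, and $\vol(L_{\bt})>n^n/n!$. Let $K_{\bt}$ be the dilate of $L_{\bt}$ of volume $n^n/n!$, which lies in the interior of $L_{\bt}$. By \Cref{thm:family}, there is $\bt$ with $e^{\bt}\bb\in K_{\bt}+e^{\bt}\Lambda$. This means that $e^{\bt}X$ meets $K_{\bt}$, which is impossible.
\end{proof}

\subsection{Prescribed signs and number fields}

\begin{proof}[Proof of \Cref{cor:signs}]
The convex body
\[
 K=\Bigl\{\by\in\R^n: y_1,\ldots,y_k\ge0,\ \sum_{i\le k}y_i+2\sum_{i>k}|y_i|\le n\Bigr\}
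\]
has volume $n^n/n!$. By \Cref{thm:cover}, there are $\bt\in H$ and a point $\bx$ of the given translate with $e^{\bt}\bx\in K$. Then $x_1,\ldots,x_k\ge0$, and the AM--GM inequality gives $2^{n-k}|x_1\cdots x_n|\le1$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:fields}]
The $n$ real embeddings of $L$ map its ring of integers to a lattice of covolume $\sqrt{D_L}$, and take the norm to the product of the coordinates. It remains to rescale this lattice and apply \Cref{thm:main}.
\end{proof}

\section{Concluding remarks}

\Cref{thm:cover} says that a single scaling works for all translates of the lattice at once. For instance, every unimodular lattice gives a covering by translates of some axis-parallel box of volume $n^n/n!<e^n$. Taking $K$ to be a Euclidean ball, we get a scaling with covering radius at most $(\sqrt{e/2\pi}+o(1))\sqrt n\approx0.658\sqrt n$. So we do not prove the bound $\sqrt n/2$ for stable lattices proposed in \cite{SW}, and this remains a very natural problem. The cross-polytope suits our argument better because it is exponentially larger than the ball it contains, while it still lies in the region $|x_1\cdots x_n|\le2^{-n}$.

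The simplex and the cross-polytope both show that the constant in \Cref{thm:cover} is sharp. It would be interesting to determine all the extremal bodies, as well as the best constant for boxes.

The proof of \Cref{lem:balance} uses all $n-1$ independent scalings, one for each possible dimension of a proper subspace. For a number field with complex places, fewer scalings preserve the norm, and we do not know how to extend \Cref{cor:fields} to this setting. Finally, our proof gives no efficient way of finding either the scaling or the lattice point. It would also be nice to have a proof of \Cref{lem:tight} which stays within convex geometry.

\appendix

\section{Proofs of the finiteness and interpolation lemmas}

\begin{proof}[Proof of \Cref{lem:finite}]
The choices of an ordered basis for every $V_P$ are parametrized by a variety $B$. Let $g_P$ be the regular function on $T\times B$ given by the product of the chosen basis of $V_P$. It does not vanish identically on any fiber $T\times\{\beta\}$. The divisor \eqref{eq:D} for the choice $\beta\in B$ is $D_\beta=\sum_P\nu(P)\dv g_P(\cdot,\beta)$.

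By Noetherian induction, it suffices to prove the following. Every irreducible locally closed $B'\subseteq B$ has a dense open subset for which there are finitely many divisors $E$ over $T$ whose inequalities \eqref{eq:admissible} imply that $D_\beta$ is log canonical for all $\beta$ in this subset.

Shrink $B'$ so that it is smooth. Take a log resolution $\pi:X\to T\times B'$ of the zero divisor of $\prod_Pg_P$ which is an isomorphism away from this divisor. Its preimage is a simple normal crossing divisor with components $G_j$. Let $a_j-1$ and $m_{jP}$ be the orders along $G_j$ of the Jacobian of $\pi$ and of $g_P\circ\pi$, respectively.

By generic smoothness, after shrinking $B'$ again we may assume that $X$ and all nonempty intersections of the $G_j$ are smooth over $B'$, and that each remaining $G_j$ maps onto $B'$. Then for every $\beta\in B'$ the fiber $X_\beta\to T$ is a log resolution of the zero divisor of $\prod_Pg_P(\cdot,\beta)$. On it, each component of $G_j\cap X_\beta$ has log discrepancy $a_j$, and $g_P(\cdot,\beta)$ vanishes along it to order $m_{jP}$. Being log canonical can be tested on a log resolution, so $D_\beta$ is log canonical if and only if
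\[
 \sum_{P\in\Pcal}\nu(P)m_{jP}\le a_j\qquad\text{for all }j .
\]
Finally, fix one $\beta\in B'$, and for each $j$ fix a component $E_j$ of $G_j\cap X_\beta$. Then $A(E_j)=a_j$ and $S_P(E_j)\ge m_{jP}$. So the inequalities \eqref{eq:admissible} for these divisors imply the displayed ones.
\end{proof}

\begin{proof}[Proof of \Cref{lem:interpolation}]
We use the following special case of H\"ormander's theorem \cite[Theorem 2.2.1$'$]{Hormander}. Let $\Omega\subseteq\C^n$ be a pseudoconvex open set, and let $\Phi$ be the sum of a plurisubharmonic function and a smooth strictly plurisubharmonic function on $\Omega$. If $\omega$ is a smooth, compactly supported, $\bar\partial$-closed $(0,1)$-form with $\int|\omega|^2e^{-\Phi}<\infty$, then there is $u$ with $\bar\partial u=\omega$ and $\int|u|^2e^{-\Phi}<\infty$. Both integrals are with respect to Lebesgue measure.

After a linear change of coordinates we may assume that $\Gamma=\Z^n$. Write $\bz=\by+i\boldsymbol\theta$ and $\zeta_j=e^{z_j}$. Then $\varphi$ becomes a function on the pseudoconvex set $\Omega=(\C^*)^n$, on which Lebesgue measure is $e^{2\sum_jy_j}\,d\by\,d\boldsymbol\theta$. Choose $\delta>0$ so small that $Q'=Q+[-\delta,\delta]^n$ contains the same integer points as $Q$, and put
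\[
 \Phi=2\varphi+2\sum_{j=1}^n\Bigl(y_j+\delta\sqrt{1+y_j^2}\Bigr).
\]
The second term is smooth and strictly plurisubharmonic on $\Omega$.

Let $\chi$ be a smooth function on $\Omega$ which equals $1$ near the image of $\bq$, and whose support is compact and contains no other point of $N(\varphi)$. Then $\omega=\bar\partial\chi$ has compact support disjoint from $N(\varphi)$, so the theorem applies and gives a function $u$. Near each point of $N(\varphi)$ the function $u$ is holomorphic, while $e^{-\Phi}$ is not integrable. Hence $u$ vanishes on $N(\varphi)$. So $F=\chi-u$ is holomorphic on $\Omega$, equals $1$ at the image of $\bq$, and vanishes on the rest of $N(\varphi)$.

It remains to locate the frequencies of $F$. We have $\Phi\le2h_{Q'}(\by)+2\sum_jy_j+O(1)$, and $\chi$ has compact support, so
\[
 \int|F|^2e^{-2h_{Q'}(\by)}\,d\by\,d\boldsymbol\theta<\infty .
\]
Expand $F=\sum_{\bx\in\Z^n}c_{\bx}\zeta^{\bx}$ in a Laurent series. By Parseval's identity, $c_{\bx}\ne0$ implies that $e^{2\ip{\bx}{\by}-2h_{Q'}(\by)}$ is integrable over $\by\in\R^n$. If $\bx\notin Q'$, then the exponent is positive on a nonempty open cone, which is impossible. So all frequencies of $F$ lie in $\Z^n\cap Q'=\Z^n\cap Q$.
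\end{proof}

\end{document}
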